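# Sharp dimension thresholds for PI-unrectifiable differentiability spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct purely PI-unrectifiable spaces on which all Lipschitz maps into $\ell_1$, and into the trace class, are differentiable almost everywhere. For every $1\le p<\infty$ we determine exactly the Ahlfors-regular dimensions in which $\ell_p$-valued differentiability forces PI-rectifiability. We also prove that every Lipschitz differentiability space differentiates $\ell_2$-valued maps.

## 1. Introduction

Metric measure spaces are complete and separable. Balls are closed and have finite positive measure. We write $\operatorname{Lip}f(x)$ and $\operatorname{lip}f(x)$ for the upper and lower limits of $r^{-1}\sup_{B(x,r)}\|f-f(x)\|$ as $r\to0$.

A *Lipschitz differentiability space* (LDS) is covered, up to a null set, by countably many charts $(U,\varphi)$. Here $\varphi:X\to\mathbb R^N$ is Lipschitz, $N\ge1$, and every Lipschitz $f:X\to\mathbb R$ has, at a.e. $x\in U$, a unique linear $Df(x)$ with $\operatorname{Lip}(f-Df(x)\varphi)(x)=0$. An LDS is a *$Y$-LDS* if the same holds for Lipschitz maps into the Banach space $Y$. It is an *RNP-LDS* if it is a $Y$-LDS for every $Y$ with the Radon–Nikodym property (RNP).

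A *PI space* is a space with a locally doubling measure and a local Poincaré inequality. We call $(X,\mu)$ *PI-rectifiable* if almost all of it is covered by countably many Borel sets $A$ admitting bi-Lipschitz embeddings $\iota$ into PI spaces $(Z,\nu)$ with $\iota_\#(\mu|_A)\ll\nu$. It is *purely PI-unrectifiable* if every such $A$ is null.

### Previous results

PI spaces are RNP-LDS, by Cheeger [6] and Cheeger–Kleiner [7]. Conversely, every RNP-LDS is PI-rectifiable, by Bate–Li [2] and Eriksson-Bique [11]. Answering a question in [9], Schioppa [19] constructed a purely PI-unrectifiable $\ell_2$-LDS with a disconnected tangent at almost every point. He asked how $\ell_1$-valued and $\ell_2$-valued differentiability compare.

The strongest examples so far are due to Bate and Wald [4]. For each $s>2$ they construct an Ahlfors $s$-regular, purely PI-unrectifiable space with one-dimensional charts. It is a $Y$-LDS for all $q$-uniformly convex $Y$ with $q<s$. It is not an $\ell_q$-LDS for $q>s$, nor a $Y$-LDS for any non-superreflexive $Y$. They also show that their construction fails for $s<2$.

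Caamano, Eriksson-Bique and Soultanis [5] ask whether every LDS is an $\ell_2$-LDS.

### New results

**Theorem 1.** *Put $s(1)=3$ and $s(p)=\max(2,p)$ for $1<p<\infty$. An Ahlfors $s$-regular $\ell_p$-LDS that is not PI-rectifiable exists if and only if $s>s(p)$. For real-valued functions the condition is $s>2$.*

This follows at once from the next two theorems. A complex Banach space is *$q$-uniformly PL-convex* [10], where $q\ge2$, if for some $c>0$ and all $u,v$,
$$\frac1{2\pi}\int_0^{2\pi}\|u+e^{\mathrm i\theta}v\|^q\,d\theta\ge\|u\|^q+c\|v\|^q .$$

**Theorem 2 (examples).** *For every $s>2$ there is a compact, Ahlfors $s$-regular, purely PI-unrectifiable space $X_s$ with a disconnected tangent at almost every point. It is a $Y$-LDS, with one two-dimensional chart, in each of these cases:*

- *(a) $Y$ is $q$-uniformly convex and $2\le q<s$;*
- *(b) $Y=\ell_1$ and $s>3$;*
- *(c) $Y$ has the RNP and is a real subspace of a $q$-uniformly PL-convex space, and $s>3q$.*

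Cases (b) and (c) are new. To my knowledge no example was known for any non-superreflexive target. The trace class has the RNP and is $2$-uniformly PL-convex (Haagerup; see [10]), so (c) applies to it for $s>6$.

Say that $\mu$ satisfies $(G_s)$ if, for a.e. $x$,
$$\sup_{K\ge1}K^{-s}\limsup_{r\to0}\frac{\mu(B(x,Kr))}{\mu(B(x,r))}<\infty .$$
Ahlfors regularity of dimension at most $s$ implies $(G_s)$.

**Theorem 3 (rigidity).** *A $Y$-LDS is an RNP-LDS, and hence PI-rectifiable, in each of these cases:*

- *(a) $(G_2)$ holds and $Y=\mathbb R$;*
- *(b) $(G_q)$ holds and $\ell_q$ is finitely representable in $Y$, where $2\le q<\infty$;*
- *(c) $\ell_1$ is finitely representable in $Y$, and either $(G_3)$ holds or all charts are one-dimensional;*
- *(d) $Y$ does not have finite cotype.*

So both the range $s>3$ and the chart dimension in Theorem 2(b) are optimal.

**Theorem 4.** *Every LDS is an $\ell_2$-LDS.*

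This solves the problem in [5] and completes the answer to Schioppa's question. Differentiability in $\ell_2$ is equivalent to real-valued differentiability. Differentiability in $\ell_1$ is strictly stronger, and it is strictly weaker than RNP-differentiability.

**Corollary 5.** *Let $Y$ be a Banach lattice with the RNP. A purely PI-unrectifiable $Y$-LDS exists if and only if $Y$ has finite cotype.*

*Proof.* Necessity is Theorem 3(d). A lattice of finite cotype can be renormed to be $q$-concave with constant $1$ for some $q\ge2$ [17, §§1.d, 1.f]. The scalar inequality $\frac1{2\pi}\int|u+e^{\mathrm i\theta}v|\,d\theta\ge(|u|^q+c|v|^q)^{1/q}$ then shows that its complexification is $q$-uniformly PL-convex. Apply Theorem 2(c). ∎

I do not claim that the exponent $3q$ is optimal, and I do not settle Corollary 5 for general Banach spaces.

**Sources of ideas.** The construction combines gluings as in [13, 16] with shortcuts as in [19, 14, 4]. The reduction to a summability estimate at the shortcuts follows [19, 4]. The use of almost flat cuts for $\ell_1$ comes from [8]. Summing functions at separated scales goes back to [1, 2, 20]. The choice of truncation level in Section 5 is inspired by [12].

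## 2. The spaces $X_s$

Fix $s>2$. Define $\alpha$ by $3^{\alpha(s-2)}=2$ and put $r_i=3^{-\lfloor\alpha i\rfloor}$ for $i\ge1$. Then $r_i^{s-2}\asymp2^{-i}$.

Give $[0,1]^2$ the sup norm, and let $\mathcal Q_i$ be its triadic squares of side $r_i$. Let $\delta_i(x)$ be the distance from $x$ to their centres, and set
$$w_i(x)=|\delta_i(x)-r_i/6|\le r_i/3 .$$
This is the distance to the boundary of the middle ninth of the square containing $x$.

Let $\Omega=[0,1]^2\times\{\pm1\}^{\mathbb N}$, with its uniform probability $\mathbb P$. For $a=(x,\omega)$ put $t_i(a)=\omega_iw_i(x)$.

Choose $i_1<i_2<\cdots$ with gaps tending to infinity so slowly that $\rho_n=r_{i_{n+1}}$ satisfies
$$\rho_n/r_{i_n}\to0,\qquad \sum_n(\rho_n/r_{i_n})^s=\infty .$$
Define
$$G_n(a)=\max\Big\{\rho_n,\ \delta_{i_n}(x),\ \max_{i_n<j<i_{n+1}}(-t_j(a))\Big\}.$$
Let $T_{i_n}$ be $t_{i_n}$ truncated to $[-G_n,G_n]$, and let $T_i=t_i$ for all other $i$.

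The space $X_s$ is the image of $\Omega$ under the continuous map
$$a\mapsto(x,(T_i(a))_i)\in\mathbb R^2\oplus_\infty c_0 ,$$
with the induced metric $d$ and the image measure $\mu$. This map is injective off a null set, and we denote points by their representatives. Truncation is $1$-Lipschitz jointly in its arguments, so
$$d((x,\omega),(x',\omega))=|x-x'|_\infty,\qquad d((x,\omega),(x,\omega'))\le2\sup_{i:\,\omega_i\ne\omega_i'}w_i(x).\tag{1}$$
Let $\sigma_n$ flip $\omega_{i_n}$. It changes only the coordinate $T_{i_n}$.

### Balls

For every $x$ and $r$,
$$\#\{i:\ r_i>r\ge w_i(x)\}\le C.\tag{2}$$
Indeed, $w_i(x)\le r$ puts a coordinate of $x$ within $r$ of $r_i(\mathbb Z\pm\frac13)$. For $r_j>r_i$, the corresponding two sets are at least $r_i/3$ apart. So at most two values $r_i>6r$ occur, and each value belongs to boundedly many indices.

Put
$$\mathcal C(a,r)=\{(x',\omega'):\ |x'-x|_\infty\le r,\ \ \omega_i'=\omega_i\text{ whenever }w_i(x)>r\}.$$
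By (1), $\mathcal C(a,r)\subset B(a,3r)$. By (2), $\mathbb P(\mathcal C(a,r))\asymp r^s$ for $r\le1$.

If $a'\in B(a,r)$ and $\omega_i'\ne\omega_i$, then $|T_i(a)|\le r$. Hence $B(a,r)\subset\mathcal C(a,r)$ unless some $n$ satisfies $G_n(a)\le r<w_{i_n}(x)$. Such an $n$ is unique, since $r_{i_{n+1}}\le r<r_{i_n}$. In that case
$$B(a,r)\subset\mathcal C(a,r)\cup\mathcal C(\sigma_na,r),\qquad d(a,\sigma_na)\le2r.\tag{3}$$
Therefore $\mu$ is Ahlfors $s$-regular.

### Disconnected tangents and unrectifiability

Let $E_n$ be the event that $\delta_{i_n}(x)<\rho_n/2$ and $\omega_j=1$ for $i_n<j<i_{n+1}$. These events involve disjoint blocks of signs and ternary digits, so they are independent. Also $\mathbb P(E_n)\asymp(\rho_n/r_{i_n})^s$. Thus a.e. $a$ lies in infinitely many $E_n$.

Let $a\in E_n$ with $n$ large. Then $|T_{i_n}|\ge\rho_n$ throughout $B(a,r_{i_n}/12)$. The function $T_{i_n}$ has opposite signs at $a$ and $\sigma_na$, which are $2\rho_n$ apart. So this ball splits into two parts at distance at least $2\rho_n$, both meeting $B(a,2\rho_n)$. Rescaling by $\rho_n^{-1}$ produces a disconnected tangent.

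Suppose that a compact set $A$ of positive measure has an embedding $\iota$ as in the definition of PI-rectifiability. Choose a density point $a$ of $A$, lying in infinitely many $E_n$, such that $\iota(a)$ is a density point of $\iota(A)$. For those $n$, choose $a'\in A$ within $o(\rho_n)$ of $\sigma_na$.

PI spaces are locally quasiconvex, so a curve of length $O(\rho_n)$ joins $\iota(a)$ to $\iota(a')$. Every point on it is within $o(\rho_n)$ of $\iota(A)$. We obtain a chain from $a$ to $a'$ in $B(a,O(\rho_n))$ with steps $o(\rho_n)$. This contradicts the splitting.

### Differentiability

Let $Y$ be as in Theorem 2 and let $f:X_s\to Y$ be $1$-Lipschitz. By the RNP, the gradient $\nabla f$ in the variable $x$ exists a.e. Write
$$f_i=\mathbb E[f\mid x,\omega_1,\dots,\omega_i],\qquad f_i-f_{i-1}=\omega_i\,\phi_i(x,\omega_{<i}).$$
Here the remaining signs are integrated out, so these functions are defined everywhere. By (1), they are $1$-Lipschitz in $x$, $\|\phi_i\|\le w_i$, and $f_i\to f$ uniformly.

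Let $\mathcal F_i$ be generated by $\mathcal Q_i$ and $\omega_{<i}$. Its atoms have probability $\asymp r_i^s$. On the atom $(Q,\omega_{<i})$, where $Q$ has centre $c_Q$, define
$$\beta_i=\|\phi_i(c_Q,\omega_{<i})\|/r_i\le1/6 .$$

**Proposition 6.** *We have $\sum_i\mathbb E\beta_i^p<\infty$ for $p>q$ in case (a), for $p>3$ in case (b), and for $p>3q$ in case (c).*

We prove this in Section 3. Assuming it, fix such a $p<s$. We finish the proof of Theorem 2 in three steps.

**Step 1: the shortcuts collapse.** To an atom $(Q,\omega_{<i_n})$ of $\mathcal F_{i_n}$ associate
$$o_n^\pm=(c_Q,\omega_{<i_n},\pm1,1,1,\dots),\qquad J_n=\|f(o_n^+)-f(o_n^-)\|\le2\rho_n .$$
If $a$ lies in this atom and $G_n(a)\le r$, the definition of $G_n$ shows that one of $o_n^\pm$ lies in $\mathcal C(a,r)$ and the other in $\mathcal C(\sigma_na,r)$. We claim that
$$J_n(a)/G_n(a)\to0\quad\text{a.e.}\tag{4}$$

Fix $\varepsilon>0$, and call the atom bad if $J_n>\varepsilon\rho_n$. The point $c_Q$ is the centre of a square of $\mathcal Q_j$ for every $j\ge i_n$. Hence
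$$J_n\le\sum_\pm\sum_{j\ge i_n}r_j\beta_j(o_n^\pm).$$
For some $m=m(\varepsilon)$, the terms with $j>i_{n+1}+m$ total at most $\varepsilon\rho_n/2$. If all other terms satisfy $\beta_j^pr_j^s\le c\rho_n^s$, they total at most
$$2c^{1/p}\rho_n\sum_{j\le i_{n+1}+m}(\rho_n/r_j)^{s/p-1}\le C_\varepsilon c^{1/p}\rho_n .$$
So, for small $c=c(\varepsilon)$, each bad atom contains an $\mathcal F_j$-atom with $i_n\le j\le i_{n+1}+m$ and $\beta_j^pr_j^s>c\rho_n^s$. Each $\mathcal F_j$-atom is used at most $m+2$ times. Consequently
$$\sum_n\rho_n^s\,\#\{\text{bad atoms of }\mathcal F_{i_n}\}\le C_\varepsilon\sum_j\mathbb E\beta_j^p<\infty .$$
If $J_n(a)>\varepsilon G_n(a)$, then the atom of $a$ is bad and $d(a,o_n^+)\le5G_n(a)\le10\rho_n/\varepsilon$. Ahlfors regularity and the Borel–Cantelli lemma give (4).

**Step 2: oscillation on the sets $\mathcal C$.** Let $a$ be a Lebesgue point of $\nabla f$ in $X_s$, and put $F(y,\omega')=f(y,\omega')-\nabla f(a)y$. We claim that $F$ has oscillation $o(r)$ on $\mathcal C(a',r)$, uniformly for $a'\in B(a,2r)$.

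First take two points of $\mathcal C(a',r)$ with the same signs. Perturb their base points independently and uniformly within distance $\varepsilon r$, and resample their common signs at the indices with $r_i\le\varepsilon r$. Integrate $\nabla F$ along the resulting segment and average. This bounds the original increment of $F$ by
$$C\varepsilon r+C_\varepsilon r^{1-s}\int_{B(a,7r)}\|\nabla F\|\,d\mu=C\varepsilon r+o(r).$$
Since $\varepsilon$ is arbitrary, such increments are $o(r)$.

It remains to change signs over the base point $x'$ of $a'$. Changing the signs with $r_i\le\varepsilon r$ costs $O(\varepsilon r)$ in total. By (2), only $O_\varepsilon(1)$ other signs can vary. To change one of them, move to a zero of $w_i$ within $r$ of $x'$, flip $\omega_i$ at no cost, and move back. Each such move costs $o(r)$. This proves the claim.

**Step 3.** Suppose that $a$ also satisfies (4). If $B(a,r)\subset\mathcal C(a,r)$, Step 2 applies directly. Otherwise (3) holds, and $n\to\infty$ as $r\to0$. Then
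$$\operatorname{osc}_{B(a,r)}F\le o(r)+J_n(a)=o(r).$$
So $f$ is differentiable at $a$ with respect to the chart $x$. The derivative is unique by (1). ∎

## 3. Proof of Proposition 6

**Case (a).** The maps $\omega_i\nabla\phi_i$ are the differences of a bounded martingale. Pisier's martingale cotype inequality [18] gives $\sum_i\mathbb E\|\nabla\phi_i\|^q<\infty$. The function $\phi_i$ has a zero in each $Q\in\mathcal Q_i$, and $p>2$. Morrey's inequality therefore gives $\mathbb E\beta_i^p\lesssim\mathbb E\|\nabla\phi_i\|^p\lesssim\mathbb E\|\nabla\phi_i\|^q$.

**Setup for (b) and (c).** Let $M_i=\mathbb E[\nabla f\mid\mathcal F_i]$ and fix $0<t<1/6$. We will find a convex function $\Phi\ge0$, bounded on bounded sets uniformly in $t$, and an integer $1\le m\lesssim\log(1/t)$, such that
$$\mathbb E[\Phi(M_{i+m})\mid\mathcal F_i]-\Phi(M_i)\gtrsim\gamma(t)\quad\text{on }\{\beta_i>t\}.\tag{5}$$
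Here $\gamma(t)=t^3$ in case (b) and $\gamma(t)=(t^3/\log(1/t))^q$ in case (c). The left side of (5) is always nonnegative. Summing over $i$ gives $\sum_i\mathbb P(\beta_i>t)\lesssim m/\gamma(t)$. Integration against $t^{p-1}dt$ then proves the proposition.

Fix an atom on which $\beta_i>t$, and rescale its square to $Q=[-\frac12,\frac12]^2$. The two choices of $\omega_i$ in $f_i/r_i$ give $1$-Lipschitz maps $u_\pm:Q\to Y$. The map $\phi=(u_+-u_-)/2$ vanishes on the boundary of $S=[-\frac16,\frac16]^2$, and $\|\phi(0)\|>t$.

Let $\Pi$ denote averaging over the grid squares of side $\ell=r_{i+m}/r_i$. By Jensen's inequality, the left side of (5) is at least
$$\mathcal E=\frac12\sum_\pm\int_Q\Phi(\Pi\nabla u_\pm)-\Phi(M),\qquad M=M_i=\frac12\sum_\pm\int_Q\nabla u_\pm .$$
With $m\lesssim\log(1/t)$ we can make $\ell$ smaller than any fixed power of $t$.

### Case (b)

Superscripts denote coordinates in $\ell_1$, and $|\cdot|$ is the Euclidean norm. Given unit vectors $e_k\in\mathbb R^2$, define
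$$\Psi(B)=\sum_k(|B^k|-e_k\cdot B^k),\qquad B\in\ell_1\times\ell_1 .$$

**Lemma 7.** *If $v_\pm:S\to\ell_1$ are $L$-Lipschitz and agree on $\partial S$, then*
$$\|v_+(0)-v_-(0)\|^3\le CL^2\sum_\pm\int_S\Psi(\nabla v_\pm).$$

*Proof.* Truncate to finitely many coordinates and interpolate on fine regular triangulations. The gradients converge boundedly a.e., so we may assume that $v_\pm$ are piecewise affine. Normalize $L=1$.

Let $D$ be the sum of integrals and $\tau=\|v_+(0)-v_-(0)\|\in(0,1/3]$. On the disc $B$ of radius $\tau/4$ about $0$, we have $\|v_+-v_-\|\asymp\tau$.

For $\xi=(k,\lambda)$ let $U^\pm=\{v_\pm^k>\lambda\}$. Let $\vartheta_\xi$ be the proportion of $B$ occupied by $U^+\triangle U^-$. Integrating against counting measure times Lebesgue measure gives
$$\int\vartheta_\xi\,d\xi\asymp\tau.\tag{6}$$

For a.e. $\xi$ the two level sets $\{v^k_\pm=\lambda\}$ are polygonal. Let $\Gamma$ be their disjoint union and $\nu$ its unit normal in the gradient direction. The relative isoperimetric inequality gives
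$$\min(\vartheta_\xi,1-\vartheta_\xi)^{1/2}\lesssim\operatorname{length}(\Gamma\cap B)/\tau .$$
By the coarea formula, $\int\operatorname{length}(\Gamma\cap B)\,d\xi\lesssim\tau^2$. Together with (6), this yields
$$\int\vartheta_\xi^{1/2}\,d\xi\lesssim\tau.\tag{7}$$

Put $D_\xi=\int_\Gamma(1-e_k\cdot\nu)$, so that $\int D_\xi\,d\xi=D$. The divergence theorem gives $\operatorname{length}\Gamma\le D_\xi+C$.

The sets $U^\pm$ agree on $\partial S$. Hence every line perpendicular to $e_k$ that meets $U^+\triangle U^-$ also meets $\Gamma$. Projecting onto the direction $e_k$ and using Cauchy–Schwarz,
$$\tau\vartheta_\xi\lesssim\int_\Gamma|e_k^\perp\cdot\nu|\le\big(2D_\xi(D_\xi+C)\big)^{1/2}.$$
Since $\tau\vartheta_\xi\le1$, it follows that $\tau^2\vartheta_\xi^2\lesssim D_\xi$. Now (6), (7) and Hölder's inequality give
$$\tau\lesssim\Big(\int\vartheta_\xi^{1/2}\Big)^{2/3}\Big(\int\vartheta_\xi^2\Big)^{1/3}\lesssim\tau^{2/3}(D/\tau^2)^{1/3}=D^{1/3}.\qquad∎$$

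Take $\Phi(B)=\sum_k|B^k|$, and choose $e_k$ with $e_k\cdot M^k=|M^k|$. Then $2\mathcal E=\sum_\pm\int_Q\Psi(\Pi\nabla u_\pm)$.

Let $\eta_h$ be a standard mollifier and $\chi=\min(1,\operatorname{dist}(\cdot,\partial S)/h)$. On $S$ put
$$v_\pm=(1-\chi)u_\pm+\chi\,(u_\pm*\eta_h).$$
These maps are $C$-Lipschitz, agree on $\partial S$, and are within $h$ of $u_\pm$. Off a boundary strip of area $O(h)$,
$$\nabla v_\pm=(\Pi\nabla u_\pm)*\eta_h+O(\ell/h).$$
Since $\Psi$ is convex, nonnegative and Lipschitz, Lemma 7 gives $(t-h)^3\lesssim\mathcal E+h+\ell/h$. Taking $h=ct^3$ with $c$ small, and $\ell\le h^2$, proves (5).

### Case (c)

Work in the ambient complex space. For $\xi\in\mathbb R^2$ put
$$\zeta=(1+\mathrm i\xi_1,\ \mathrm i\xi_2),\qquad z=(\bar\zeta_2,-\bar\zeta_1)/|\zeta|,\qquad \hat\phi(\xi)=\int_S\phi(x)e^{\zeta\cdot x}dx .$$
Dot products are bilinear. Then $z\cdot\bar\zeta=0$ and $|z\cdot\zeta|=2|\xi_2|/|\zeta|$.

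The function $1_S\phi\,e^{x_1}$ is $C$-Lipschitz on $\mathbb R^2$. Convolve it with a Schwartz approximate identity of scale $h$ and spectrum in $\{|\xi|\le1/h\}$. Fourier inversion gives
$$t\lesssim h+\int_{|\xi|\le1/h}\|\hat\phi\|\,d\xi .$$
The strip $|\xi_2|<h^2$ contributes $O(h)$. Take $h=ct$ with $c$ small, and let $V=\{|\xi|\le1/h,\ |\xi_2|\ge h^2\}$. Then
$$\int_V\|\hat\phi\|\,d\xi\gtrsim t,\qquad\int_V|z\cdot\zeta|^{-1}d\xi\lesssim t^{-2}\log(1/t).$$
Let $\nu$ be the probability measure on $V$ with density proportional to $|z\cdot\zeta|^{-1}$. It depends only on $t$. By Jensen's inequality,
$$\int|z\cdot\zeta|^q\|\hat\phi\|^q\,d\nu\gtrsim\gamma(t).\tag{8}$$

Take $\Phi(B)=\int\|z\cdot B\|^q\,d\nu$. Fix $\xi$, and let $\psi=\frac12 1_Se^{\zeta\cdot x}$, so that $|\psi|\le1$. For each $\theta$, the functions $\frac12(1\pm\operatorname{Re}(e^{\mathrm i\theta}\psi))$ form a probability density on $Q\times\{\pm\}$. Under this density the mean of $z\cdot\Pi\nabla u_\pm$ is
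$$z\cdot M+\int_S(z\cdot\Pi\nabla\phi)\operatorname{Re}(e^{\mathrm i\theta}\psi)=z\cdot M-\tfrac14e^{\mathrm i\theta}(z\cdot\zeta)\hat\phi(\xi)+O(|\zeta|\ell).$$
Here we removed $\Pi$ and integrated by parts. The term containing $e^{-\mathrm i\theta}$ vanishes because $z\cdot\bar\zeta=0$.

Apply Jensen's inequality to $\|\cdot\|^q$, average over $\theta$, and use PL-convexity:
$$\frac12\sum_\pm\int_Q\|z\cdot\Pi\nabla u_\pm\|^q\ge\|z\cdot M\|^q+c|z\cdot\zeta|^q\|\hat\phi(\xi)\|^q-C\ell/h .$$
Integrate against $\nu$ and take $\ell$ below a large power of $t$. By (8), this proves (5). ∎

## 4. Tools for arbitrary differentiability spaces

We use three known facts.

- **(F1)** In an LDS, porous sets are null and $\mu$ is pointwise doubling [3]. Thus the Vitali and Lebesgue theorems hold. For Borel $E$ and a.e. $x\in E$, we have $\operatorname{dist}(y,E)=o(d(x,y))$ as $y\to x$. Almost all of the space is a countable union of compact, metrically doubling sets [1].
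- **(F2)** In an LDS, $\operatorname{Lip}u=\operatorname{lip}u$ a.e. for every real Lipschitz $u$ [20, 9].
- **(F3)** A Banach-valued Lipschitz map on a doubling subset of a metric space has a Lipschitz extension to the whole space [15].

By (F1) and (F3), an LDS is a $Y$-LDS exactly when these compact pieces are. Condition $(G_s)$ also passes to the pieces.

So from now on $X$ is compact and metrically doubling, $\mu(X)=1$, and there is a single $1$-Lipschitz chart $\varphi:X\to\mathbb R^N$. After decomposing further, the supremum in $(G_s)$ is uniformly bounded whenever that condition is assumed. We may also assume that, for a constant $\kappa$,
$$\operatorname{Lip}f\le\|Df\|\le\kappa\operatorname{Lip}f$$
at a.e. point of differentiability. Write
$$g^*(x)=\sup_{y\ne x}\frac{\|g(y)-g(x)\|}{d(x,y)} .$$

**Lemma 8.** *Let $X$ be a $Y$-LDS and let $g_n:X\to Y$ be Lipschitz. Suppose that $\|g_n\|_\infty\to0$, that $\operatorname{Lip}g_n\to0$ in measure, and that $\mu\{g_n^*>L\}\to0$ for some $L$. Then $g_n^*\to0$ in measure.*

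*Proof.* Suppose instead that $\mu\{g_n^*>\varepsilon\}>\varepsilon$ along a subsequence. Passing to a further subsequence, choose $\tau_n\downarrow0$ and sets $N_n$ of measure at most $2^{-n}$ such that $\|g_n\|_\infty\le2^{-n-1}\tau_{n-1}$ and, for $x\notin N_n$,
$$g_n^*(x)\le L,\qquad\|g_n(y)-g_n(x)\|\le2^{-n}d(x,y)\ \text{ if }d(x,y)\le\tau_n .$$
The last inequality also holds if $d(x,y)\ge\tau_{n-1}$.

Let $G=\sum_{n>k}g_n$ and $E=X\setminus\bigcup_{n>k}N_n$. On $E$ we have $G^*\le L+1$, and the radii $\tau_n$ show that $\operatorname{lip}G\le2^{-k}$. At points of $E$ where $g_n^*>\varepsilon$ infinitely often, $\operatorname{Lip}G\ge\varepsilon-2^{-k}$. So for large $k$, $\operatorname{Lip}G>\operatorname{lip}G$ on a subset of $E$ of positive measure.

Extend $G|_E$ to a Lipschitz map $\tilde G$. Then $\|G-\tilde G\|\le C\operatorname{dist}(\cdot,E)$, so $G$ is differentiable a.e. on $E$ by (F1). By (F2) and continuity in $v$, at a.e. point we have $\operatorname{Lip}\langle v,\varphi\rangle=\operatorname{lip}\langle v,\varphi\rangle$ for all $v$. At such a point, every linear $T:\mathbb R^N\to Y$ satisfies
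$$\operatorname{Lip}(T\varphi)=\sup_{\|y^*\|\le1}\operatorname{Lip}(y^*T\varphi)\le\operatorname{lip}(T\varphi).$$
Thus $\operatorname{Lip}G=\operatorname{lip}G$ a.e. on $E$, a contradiction. ∎

The next lemma is essentially known [20, 5]. We include a short proof.

**Lemma 9.** *(i) If $u_n:X\to\mathbb R$ are uniformly Lipschitz and tend to $0$ uniformly, then $Du_n\to0$ weak\* in $L^\infty$.*

*(ii) Let $Z$ have the RNP and let $f:X\to Z$ be Lipschitz. There is a bounded, strongly measurable $Tf:X\to L(\mathbb R^N,Z)$ such that $D(z^*f)=z^*Tf$ a.e., for each $z^*\in Z^*$.*

*Proof.* (i) Otherwise Mazur's lemma gives such a sequence with $Du_n\to v$ a.e., where $v$ is not a.e. zero. Since $\liminf_m(u_n-u_m)^*\ge u_n^*$, we can choose $m(n)>n$ with
$$(u_n-u_{m(n)})^*\ge|Du_n|/\kappa-1/n$$
off a set of measure $1/n$. This contradicts Lemma 8.

(ii) We may take $Z$ separable. For $\psi\in L^1$, part (i) shows that $z^*\mapsto\int\psi\,D_j(z^*f)\,d\mu$ is weak\* sequentially continuous. It is therefore given by an element of $Z$. The resulting bounded operator $L^1\to Z$ has a density by the RNP. ∎

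Thus, if $f$ is not differentiable a.e., there are $\varepsilon_0>0$ and a Borel set $A$ of positive measure with
$$\operatorname{Lip}(f-Tf(x)\varphi)(x)>\varepsilon_0\qquad(x\in A).\tag{9}$$

**Separation of scales.** Fix $\gamma>0$. Let $g_1,g_2,\dots$ be Lipschitz maps and put $S_n=g_1+\dots+g_n$. Suppose that each $\|g_j\|_\infty$ is small enough in terms of $\gamma$ and the preceding maps. Then $\|S_n\|_\infty\le\gamma$ and, off a set of measure at most $\gamma$,
$$\Big|S_n^*-\max_{j\le n}g_j^*\Big|\le\max_{j\le n}\operatorname{Lip}S_j+\gamma.\tag{10}$$

To see this, let $S$ be Lipschitz and $\eta>0$. For small $\rho$, the following holds off a set of measure $\eta$. The difference quotients of $S$ at distances at most $\rho$ are at most $\operatorname{Lip}S+\eta/2$, and those at larger distances have supremum at least $S^*-\eta/2$. Hence $\|g\|_\infty\le\eta\rho/4$ implies
$$\max(S^*,g^*-\operatorname{Lip}S)-\eta\le(S+g)^*\le\max(S^*,g^*+\operatorname{Lip}S)+\eta .$$
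Induction with $\eta=2^{-j}\gamma$ gives (10).

**Definition.** A Borel set $A$ of positive measure is *$q$-cheap* if there is $c>0$ with the following property. For every $\delta>0$ there is $\theta>0$ such that, for every compact $A'\subset A$ with $\mu(A')\ge\mu(A)/2$, there are $1$-Lipschitz $v:X\to\mathbb R$ of arbitrarily small sup norm for which $P=A'\cap\{v^*>c\}$ satisfies
$$\mu(P)\ge\theta,\qquad\int_X(\operatorname{Lip}v)^q\,d\mu\le\delta\mu(P).$$

**Lemma 10.** *No set is $2$-cheap. If $X$ is a $Y$-LDS and $\ell_q$ is finitely representable in $Y$, then no set is $q$-cheap.*

*Proof.* Suppose $A$ is $q$-cheap, and fix $\delta=\gamma$. Choose $v_j$ and $P_j$ successively, taking $A'$ disjoint from the earlier sets $P_j$. After $n\le1/\theta$ steps the disjoint sets $P_j$ cover at least half of $A$. Also $\sum_j\int(\operatorname{Lip}v_j)^q\le\delta$.

For the second assertion, take $g_j=v_je_j\in\ell_q$. Then $\int\max_j(\operatorname{Lip}S_j)^q\le\delta$. For the first, take $g_j=\pm v_j$. By Doob's inequality some choice of signs gives $\int\max_j(\operatorname{Lip}S_j)^2\le4\kappa^2\delta$. There are finitely many sign choices at each stage, so we can choose the $v_j$ small enough that (10) holds for all of them.

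Let $\delta\to0$. The maps $S_n$ tend to $0$ uniformly, and $\operatorname{Lip}S_n\to0$ in measure. By (10), $\mu\{S_n^*>2\}\to0$, while $\mu\{S_n^*>c/2\}\ge\mu(A)/2-o(1)$. This contradicts Lemma 8, after embedding $\ell_q^n$ in $Y$ with distortion $2$ in the vector-valued case. ∎

## 5. Proof of Theorem 4

Suppose that a $1$-Lipschitz $f:X\to\ell_2$ satisfies (9). We show that $A$ is $2$-cheap, contradicting Lemma 10. Put $\varepsilon=\min(1,\varepsilon_0/2)$. In this section $c,C>0$ depend only on $X$, $\varepsilon$ and $\mu(A)$.

Fix $\delta\in(0,1/2)$ and a large $\Lambda=\Lambda(\delta)$. Let $A'\subset A$ be compact with $\mu(A')\ge\mu(A)/2$. Choose an open $O\supset A'$ with $\mu(O\setminus A')\le e^{-\Lambda}$.

Let $Q_n$ be the projection onto the coordinates beyond $n$. The map $(I-Q_n)f$ has derivative $(I-Q_n)Tf$ a.e., and $Q_nTf\to0$ pointwise. Therefore $\liminf_n(Q_nf)^*\ge\varepsilon_0$ a.e. on $A$. For $m\gg n\gg1$, the map $g=(Q_n-Q_m)f$ is $1$-Lipschitz, has finite-dimensional range, and satisfies
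$$\mu\{\operatorname{Lip}g>e^{-\Lambda}\}\le e^{-\Lambda},\qquad\mu(A'\cap\{g^*>\varepsilon\})>\mu(A)/4 .$$
Since $f(X)$ is compact, $\|g\|_\infty$ can be made arbitrarily small.

Let $\Gamma$ be a standard Gaussian vector in the range space, and put $h=\langle g,\Gamma\rangle$. Since $X$ is doubling, Dudley's entropy bound gives
$$\mathbb E\sup_{B(x,r)}|h-h(x)|\le Cr,\qquad\mathbb E\|h\|_\infty\to0\ \text{ as }\|g\|_\infty\to0.\tag{11}$$
We also use Gaussian concentration: a $1$-Lipschitz function of $\Gamma$ has variance at most $1$, and exceeds its mean by $t$ with probability at most $e^{-t^2/2}$.

**Step 1: a stopping radius.** Define
$$H(x,r)=\sup_y\frac{|h(y)-h(x)|}{r+d(x,y)} .$$
This is a $1$-Lipschitz function of $\Gamma$. By the triangle inequality, $H(x,r)\le4H(z,r)$ if $d(x,z)\le r$.

The mean $\mathbb EH(x,r)$ is continuous and nonincreasing in $r$. It tends to $0$ as $r\to\infty$, and its limit at $0$ is at least $\sqrt{2/\pi}\,g^*(x)$. So where $g^*>\varepsilon$, there is a least $R(x)>0$ with $\mathbb EH(x,R(x))=\varepsilon/2$.

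Choose $E\subset A'\cap\{g^*>\varepsilon\}$ with $\mu(E)\ge\mu(A)/4$ and $\inf_ER>0$. Put
$$\rho(x)=\inf_{z\in E}\big(R(z)+d(x,z)\big),\qquad H(x)=H(x,\rho(x)).$$
Then $\rho$ is positive and $1$-Lipschitz. We have $\mathbb EH\le2\varepsilon$ on $X$, and $\mathbb EH\ge\varepsilon/2$ on $E$. By the Paley–Zygmund inequality,
$$\mathbb P(H(x)>\varepsilon/4)\ge c\qquad(x\in E).\tag{12}$$

**Step 2: modifying $h$ below that radius.** Take a finite Whitney partition of unity $(\chi_i)$ for $\rho$. Thus $\chi_i$ is $C/\rho_i$-Lipschitz and supported in $B(x_i,\rho_i/4)$, where $\rho_i=\rho(x_i)$. Let $I(x)$ be the set of indices whose ball meets $B(x,\rho(x)/4)$. Then $\#I(x)\le C$. For $i\in I(x)$ we have $\rho_i\asymp\rho(x)$ and $x\in B(x_i,\rho_i)$.

Let $N_i$ be an $e^{-\Lambda}\rho_i$-net of $B(x_i,\rho_i)$ with at most $e^{C\Lambda}$ points. Call $i$ *good* if, for all $y,y'\in N_i$,
$$|h(y)-h(y')|\le\Lambda|g(y)-g(y')|,\qquad\sup_{B(y,e^{-\Lambda}\rho_i)}|h-h(y)|\le\Lambda e^{-\Lambda}\rho_i .$$
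By (11), concentration and a union bound, $i$ fails to be good with probability at most $e^{C\Lambda-(\Lambda-C)^2/2}\le e^{-\Lambda}$.

If $i$ is good, McShane's theorem gives a $\Lambda$-Lipschitz real function $\Theta_i$ on the range space, with $\Theta_i\circ g=h$ on $N_i$ and $|\Theta_i|\le\|h\|_\infty$. Put $u_i=\Theta_i\circ g$ in this case, and $u_i=h$ otherwise. In both cases $|u_i-h|\le2\Lambda e^{-\Lambda}\rho_i$ on $B(x_i,\rho_i)$.

Let $u=\sum_i\chi_iu_i$. Then $\|u\|_\infty\le\|h\|_\infty$ and $|u-h|\le C\Lambda e^{-\Lambda}\rho$. Since $\rho$ is $1$-Lipschitz,
$$\Big|\sup_y\frac{|u(y)-u(x)|}{\rho(x)+d(x,y)}-H(x)\Big|\le C\Lambda e^{-\Lambda}.\tag{13}$$

Call $x$ *regular* if every $i\in I(x)$ is good, $H(x)\le\Lambda$, and $\operatorname{Lip}g(x)\le e^{-\Lambda}$. The irregular set has expected measure at most $Ce^{-\Lambda}$. We have the identity
$$u(y)-u(x)=\sum_i\chi_i(y)\big(u_i(y)-u_i(x)\big)+\sum_i\big(\chi_i(y)-\chi_i(x)\big)\big(u_i(x)-h(x)\big).$$
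For regular $x$ and $d(x,y)\le\rho(x)/4$, it gives
$$|u(y)-u(x)|\le\Lambda|g(y)-g(x)|+C\Lambda e^{-\Lambda}d(x,y).$$
Using (13) for the remaining $y$, we obtain
$$u^*\le C\Lambda,\qquad\operatorname{Lip}u\le C\Lambda e^{-\Lambda}\qquad\text{at regular points.}\tag{14}$$

By (12), with probability at least $c$ we have $\mu(E\cap\{H>\varepsilon/4\})\ge c$. By Markov's inequality and (11), we can fix such an outcome for which the irregular set has measure at most $Ce^{-\Lambda}$ and $\|u\|_\infty$ is as small as desired.

**Step 3: choosing a truncation level.** Let $A''$ be the set of regular points in $A'$, and put
$$m_j=\mu\big(A''\cap\{u^*>2^j\varepsilon/8\}\big).$$
By (13), $m_0\ge c$. By (14), $m_J=0$ for some $J\le C\log\Lambda$. Let $j$ be the first index with $m_{j+1}\le\delta m_j$. Then
$$m_j\ge c\,\delta^{C\log\Lambda}.\tag{15}$$
This lower bound is a negative power of $\Lambda$, whereas the errors above are exponentially small.

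Put $\lambda=2^j\varepsilon/8$ and $E'=A''\cap\{u^*\le2\lambda\}$. Let $u^+$ and $u^-$ be the largest and smallest $2\lambda$-Lipschitz extensions of $u|_{E'}$, truncated at $\pm\|u\|_\infty$. Since $u^*\le2\lambda$ on $E'$, we have $u^-\le u\le u^+$ on all of $X$.

Thus, if $x\in E'$ and $u^*(x)>\lambda$, then $(u^+)^*(x)>\lambda$ or $(u^-)^*(x)>\lambda$. These points have measure $m_j-m_{j+1}\ge m_j/2$. So one of the $1$-Lipschitz functions $v=u^\pm/(2\lambda)$ satisfies
$$\mu(A'\cap\{v^*>1/2\})\ge m_j/4 .$$

If $O\ne X$, truncate $v$ further at $\pm\operatorname{dist}(\cdot,X\setminus O)$. When $\|v\|_\infty$ is small, this changes nothing within distance $4\|v\|_\infty$ of $A'$, so the last inequality persists.

By (F1), $\operatorname{Lip}v=\operatorname{Lip}u/(2\lambda)$ a.e. on $E'$, and $\operatorname{Lip}v=0$ a.e. off $O$. By (14) and (15), for $\Lambda$ large in terms of $\delta$,
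$$\int(\operatorname{Lip}v)^2\,d\mu\le Ce^{-\Lambda}+m_{j+1}\le2\delta m_j .$$
Since $\delta$ was arbitrary, $A$ is $2$-cheap. ∎

## 6. Proof of Theorem 3

Case (d) follows from (b). Indeed, pointwise doubling decomposes the space into pieces each satisfying some $(G_q)$. By the Maurey–Pisier theorem, every $\ell_q$ is finitely representable in a space without finite cotype.

For the other cases, suppose that $X$ is not an RNP-LDS. Take $f$ and $A$ as in (9), with $A$ consisting of Lebesgue points of $Tf$. We may assume $(G_s)$ at every point of $A$, where $s=2$, $q$ or $3$ according to the case. For one-dimensional charts, any finite $s$ will do.

For $x\in A$, apply norming functionals to $f-f(x)-Tf(x)(\varphi-\varphi(x))$ and divide by a common Lipschitz bound. This gives $\varepsilon\in(0,1)$ with the following property. For every $x\in A$ and $K=2^k\ge4$, there are arbitrarily small $r$ and $1$-Lipschitz $h:X\to\mathbb R$ with
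$$h(x)=0,\qquad\sup_{B(x,r)}|h|>\varepsilon r,\qquad\int_{B(x,Kr)}\operatorname{Lip}h\,d\mu\le K^{-1}\mu(B(x,r)).\tag{16}$$

Truncate $h$ so that $|h|\le r$. Let $\chi$ be $\ln(Kr/d(x,\cdot))/\ln K$ truncated to $[0,1]$, and put $\psi=\chi h$. Then $\psi$ is $2$-Lipschitz, equals $h$ on $B(x,r)$, and vanishes off $B(x,Kr)$. Moreover,
$$\operatorname{Lip}\psi\le1_{B(x,Kr)}\operatorname{Lip}h+\frac{r\,1_{\{r\le d(x,\cdot)\le Kr\}}}{d(x,\cdot)\ln K}.\tag{17}$$
Every function $w$ that equals $h$ on $B(x,r)$ has $w^*>3\varepsilon/8$ on $B(x,\varepsilon r/4)$.

Let $A'\subset A$ have measure at least $\mu(A)/2$. By Vitali's theorem, finitely many disjoint balls $B(x_i,Kr_i)$ as in (16) cover half of $A'$. Their centres can be taken in any full-measure subset of $A'$, and their radii as small as we like. Using density points and $(G_s)$, we arrange that $P=A'\cap\bigcup_iB(x_i,\varepsilon r_i/4)$ satisfies
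$$C\mu(P)\ge\sum_i\mu(B(x_i,r_i))\ge cK^{-s}\mu(A),\tag{18}$$
with $c,C$ independent of $K$.

### Cases (a) and (b)

Here $s=q\ge2$, with $q=2$ in case (a). Summing (17) over dyadic annuli gives, for small $r$,
$$\int(\operatorname{Lip}\psi)^q\,d\mu\le C(K^{-1}+k^{1-q})\,\mu(B(x,r)).$$
The function $v=\frac14\sum_i\psi_i$ is $1$-Lipschitz, and $v^*>3\varepsilon/32$ on $P$. By (18), taking $k$ large shows that $A$ is $q$-cheap. This contradicts Lemma 10.

### Case (c)

We gain one dimension by confining $\psi$ to a slab.

**A slab estimate.** For a.e. $x$, every $\lambda>0$, all sufficiently small $R$, and all unit vectors $e\in\mathbb R^N$,
$$\mu\{y\in B(x,R):|\langle e,\varphi(y)-\varphi(x)\rangle|\le\lambda R\}\le3\kappa\lambda\,\mu(B(x,2R)).\tag{19}$$

To prove this, note first that at a.e. $x$,
$$\Big|\int Du\,d\mu\Big|=o(\mu(B(x,R))),$$
uniformly over $1$-Lipschitz $u$ with $|u|\le R$ that vanish off $B(x,R)$. Otherwise, sum the offending functions over finer and finer disjoint Vitali families. This gives $2$-Lipschitz functions tending uniformly to $0$, for which one component of $\int Du\,d\mu$ stays bounded below by a positive number. That contradicts Lemma 9(i).

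We may assume $\lambda\le1$. Let $\Theta$ be a $C^1$ function with $|\Theta|\le2\lambda R$, $0\le\Theta'\le1$, and $\Theta'=1$ on $[-\lambda R,\lambda R]$. Let $\chi_0$ be a $1/R$-Lipschitz cutoff between $B(x,R)$ and $B(x,2R)$. Apply the preceding estimate to $u=\chi_0\,\Theta(\langle e,\varphi-\varphi(x)\rangle)$. Since
$$\langle Du,e\rangle\ge\chi_0\Theta'-2\kappa\lambda1_{B(x,2R)},$$
we obtain (19).

**The local perturbation.** Fix $\gamma\in(0,1)$. Let $\omega:\mathbb R\to[0,1]$ be $C^1$ and $1$-Lipschitz, equal to $1$ on $[-1,1]$ and to $0$ off $[-3,3]$. For a unit vector $e$, put
$$\psi_e=\psi\cdot\omega\big(\gamma\langle e,\varphi-\varphi(x)\rangle/(2r)\big).$$
This function is $3$-Lipschitz and equals $h$ on $B(x,r)$. We can write
$$\gamma^{-1}D\psi_e=ae+b,\qquad|a|\le\tfrac12,\qquad|b|\le\kappa\gamma^{-1}\operatorname{Lip}\psi,$$
where $b$ vanishes off the slab $\{|\langle e,\varphi-\varphi(x)\rangle|\le6r/\gamma\}$. Define
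$$\Delta_e=\tfrac12\sum_\pm|e\pm\gamma^{-1}D\psi_e|-1 .$$
We claim that, for large $k$ and small $r$,
$$\sup_e\int\Delta_e\,d\mu\le C_\gamma k^{-1}\mu(B(x,r)).\tag{20}$$

For $t>0$ we have $|te\pm b|\le t\pm\langle e,b\rangle+|b|^2/(2t)$. Taking $t=1\pm a$ gives $\Delta_e\le|b|^2$. Under $(G_3)$, estimate (19) shows that the slab meets $B(x,2^jr)$ in measure at most $C_\gamma4^j\mu(B(x,r))$, for $j\le k$. Then (16) and (17) give (20).

If instead $N=1$, then
$$\Delta_e\le(|b|-\tfrac12)_+\le\kappa\gamma^{-1}1_{B(x,Kr)}\operatorname{Lip}h$$
once $\ln K\ge2\kappa/\gamma$. Again (20) follows.

**The iteration.** Let $\sigma_1,\sigma_2,\dots$ be independent random signs. We construct random Lipschitz functions $F_n$, depending on $\sigma_1,\dots,\sigma_n$, and view them as maps into $L_1(\sigma)$. Put
$$F_0=\gamma\varphi_1,\qquad Z_n=\gamma^{-1}\mathbb E|DF_n| ,$$
so that $Z_0=1$. Given $F_{n-1}$, let
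$$A'=A\setminus\big(P_1\cup\dots\cup P_{n-1}\cup\{Z_{n-1}>2\}\big).$$
Stop if $\mu(A')<\mu(A)/2$. Otherwise choose balls and $P_n=P$ as in (18). Take the centres to satisfy (19) and to be Lebesgue points of the finitely many possible functions $DF_{n-1}$.

Write $DF_{n-1}(x_i)=\gamma m_ie_i$, with random $m_i\ge0$ and random unit vectors $e_i$. Set
$$g_n=\sigma_n\sum_im_i\psi_{i,e_i},\qquad F_n=F_{n-1}+g_n .$$
By Jensen's inequality $Z_n\ge Z_{n-1}\ge1$, so $\mathbb Em_i=Z_{n-1}(x_i)\in[1,2]$. Hence, as a map into $L_1$, $g_n$ is $12$-Lipschitz and $g_n^*\ge3\varepsilon/8$ on $P_n$. We take the radii small enough for (10).

Off the balls, $Z_n=Z_{n-1}$. On the $i$-th ball,
$$Z_n-Z_{n-1}\le\mathbb E[m_i\Delta_{e_i}]+2\gamma^{-1}\mathbb E|DF_{n-1}-DF_{n-1}(x_i)| .$$
For small radii, (18), (20) and the Lebesgue point property give
$$\int(Z_n-Z_{n-1})\,d\mu\le C_\gamma k^{-1}\mu(P_n).$$
Fix $k$ at the outset so large that $C_\gamma/k\le\gamma$. The sets $P_n$ are disjoint, so $\mu\{Z_n>2\}\le\int(Z_n-1)\,d\mu\le\gamma$ at every stage.

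By (18) the process stops after finitely many steps, say $n$. Then $\mu(\bigcup_jP_j)\ge\mu(A)/2-\gamma$. Off $\{Z_n>2\}$, every $S_j=F_j-F_0$ with $j\le n$ has $\operatorname{Lip}S_j\le3\gamma$ a.e. By (10),
$$\|S_n\|_\infty\le\gamma,\qquad\mu\{S_n^*>16\}\le2\gamma,\qquad\mu\{S_n^*\ge3\varepsilon/8-4\gamma\}\ge\mu(A)/2-3\gamma .$$
The map $S_n$ takes values in $L_1(\{\pm1\}^n)\cong\ell_1^{2^n}$, which embeds in $Y$ with distortion $2$. Letting $\gamma\to0$ contradicts Lemma 8.

Thus $X$ is an RNP-LDS in every case. It is PI-rectifiable by [2, 11]. ∎
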